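\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\blurb}[1]{\begin{quote}\emph{#1}\end{quote}}

\begin{document}

\title{A Riesz--Sobolev inequality on spheres and sharp expansion of action sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

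\begin{abstract}
We prove the Riesz--Sobolev inequality on spheres of every dimension: when one set is moved by a rotation drawn from a second set, its average overlap with a third set is largest for caps. The same bound holds on many other compact homogeneous spaces.

As an application, we find the optimal lower bound for action sets of all sizes in every ergodic action whose Kronecker--Mackey factor is a sphere. We also show that the inequality in the strong Breuillard--Green conjecture holds for arbitrary subsets of $\SO(3)$ on average along every circle subgroup, and without averaging for sets with infinitely many symmetries. The proof uses a maximum principle in place of symmetrization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Kneser's inequality says that in a compact connected abelian group, no two sets have a smaller sumset than two arcs of a circle with the same measures. It is exact, and it applies to sets of every size. In semisimple groups there are no arcs, and sets grow strictly faster. In this paper we determine the exact rate of growth for rotation groups acting on spheres, and we draw consequences for ergodic actions and for product sets.

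\begin{definition}
If a group acts on a set $Y$, then the \emph{action set} of a subset $A$ of the group and a subset $B\subset Y$ is $AB=\{ay : a\in A,\ y\in B\}$.

Let $\sigma_n$ be the rotation-invariant probability measure on $S^n$, let $d$ be the geodesic distance, and let $D(x,r)$ be the closed cap with center $x$ and radius $r$. Put $V_n(r)=\sigma_n(D(x,r))$, so that $V_n(r)=1$ for $r\geq\pi$. The \emph{$n$-radius} $r_n(E)\in[0,\pi]$ of a measurable subset $E$ of a probability space is the radius of a cap in $S^n$ with the same measure as $E$.
\end{definition}

Throughout, $m_K$ and $m_Y$ denote the invariant probability measures on a compact group $K$ and on a homogeneous space $Y$. Products of Borel sets are analytic, hence measurable. Note that $r_n(E^c)=\pi-r_n(E)$.

There is an obvious family of slowly growing sets. Fix $o\in S^n$ and consider the \emph{tubes}
\[
N(r)=\{g\in\SO(n+1) : d(go,o)\leq r\},\qquad 0\leq r\leq \pi .
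\]
The $n$-radius of $N(r)$ is $r$, and
\begin{equation}\label{add}
N(r)D(o,s)=D(o,r+s)\quad\text{and}\quad N(r)N(s)=N(r+s)\qquad (r+s\leq\pi).
\end{equation}
Radii therefore add for tubes and caps. The question is whether any other sets do better.

We first recall what is known. Since $V_1(r)=r/\pi$, the inequality of Kneser \cite{Kn}, extended to all compact connected groups by Kemperman \cite{Ke}, says that $1$-radii are superadditive. Bj\"orklund and Fish \cite{BF} proved a dynamical form of it: for an ergodic action of a countable amenable group on $(Y,\nu)$, a spread-out set $A$ and a non-null set $B$,
\[
\nu(AB)\geq\min(1,d^*(A)+\nu(B)).
\]
They showed that, barring periodicity, equality forces $A$ into the pull-back of an arc in the circle or of a tube in $\operatorname{O}(2)$. In particular it cannot occur for perfect groups, and they asked how close to equality one can then get.

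For compact semisimple Lie groups, Jing and Tran \cite{JT} improved Kemperman's inequality by a small absolute factor. Answering a question of Breuillard and Green, Jing, Tran and Zhang \cite{JTZ} showed that sufficiently small subsets of $\SO(3)$ have doubling at least $4-\eps$, and Machado \cite{Ma} found the asymptotically optimal constant for every compact connected Lie group. These results are not exact at any positive measure. The exact bound
\begin{equation}\label{BG}
m_{\SO(3)}(A^2)\geq 4a(1-a)\qquad\text{for open $A$ of measure $a\leq 1/2$},
\end{equation}
together with a description of its equality cases, is the \emph{strong Breuillard--Green conjecture} of \cite{JTZ}. Since $V_2(r)=\sin^2(r/2)$, it says that $r_2(A^2)\geq 2r_2(A)$.

In analysis, the natural strengthening of such bounds is the rearrangement inequality for three functions of Riesz \cite{Ri} and Sobolev \cite{So}. It is known on the circle \cite{FL,Ba} and on compact connected abelian groups \cite{Ta,CI}. On higher-dimensional spheres, Baernstein and Taylor \cite{BT} proved it when one of the three functions is already a decreasing function of the distance. To our knowledge the general case has remained open.

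As a warm-up, we state the answer to the question above.

\begin{theorem}[Warm-up]\label{warm}
Let $n\geq2$. If $A\subset\SO(n+1)$ and $B\subset S^n$ are Borel sets of positive measure, then
\[
r_n(AB)\geq\min\big(\pi,\ r_n(A)+r_n(B)\big).
\]
\end{theorem}

By \eqref{add}, this is sharp for every choice of the two measures.

\subsection{Main results}

Theorem \ref{warm} will follow from a rearrangement inequality, which needs much less symmetry than that of a sphere. Our framework is the following:
\begin{itemize}
\item $K$ is a compact connected Lie group, whose Lie algebra $\fk$ carries an $\Ad$-invariant inner product;
\item $L$ is a closed subgroup, and $Y=K/L$;
\item $n\geq2$ is an integer.
\end{itemize}

\begin{definition}[Round space]
A subspace $\fp\subset\fk$ is \emph{round} for a closed subgroup $L_o<K$ if $\Ad(L_o)$ preserves $\fp$ and acts transitively on its unit sphere. We say that $Y$ is \emph{$n$-round} if there is a closed subgroup $L_o<L$ such that $\fk$ is generated, as a Lie algebra, by the Lie algebra of $L_o$ and the $n$-dimensional subspaces which are round for $L_o$.
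\end{definition}

The sphere $S^n$ is $n$-round, as is every compact rank-one symmetric space of dimension $n$. If $\fk$ is simple and $L$ is infinite, then $K/L$ is $2$-round (Lemma \ref{examples}).

For functions $f_1,f_2$ on $Y$ and $k$ on $K$, put
\[
T(f_1,f_2,k)=\int_K k(g)\int_Y f_1(y)f_2(g^{-1}y)\,dm_Y(y)\,dm_K(g).
\]
We compare $T$ with its value for two caps and a tube. Given $a,b,c\in[0,1]$, let $\alpha,\beta,\gamma\in[0,\pi]$ be the radii of caps with these measures, and set
\begin{equation}\label{defJ}
J_n(a,b,c)=\sigma_n^{\otimes3}\big\{(x,y,z) : d(x,y)\leq\alpha,\ d(x,z)\leq\beta,\ d(y,z)\leq\gamma\big\}.
\end{equation}
This function is symmetric, and it equals $T(1_{D(o,\alpha)},1_{D(o,\beta)},1_{N(\gamma)})$ when $Y=S^n$. Our first main result is proved in Section \ref{sec:gradient}.

\begin{theorem}[Riesz--Sobolev inequality]\label{RS}
Suppose that $Y$ is $n$-round. If $f_1,f_2:Y\to[0,1]$ and $k:K\to[0,1]$ are measurable, with integrals $a$, $b$ and $c$, then
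\[
T(f_1,f_2,k)\leq J_n(a,b,c).
\]
\end{theorem}

The next result is its Brunn--Minkowski form. It contains Theorem \ref{warm}.

\begin{theorem}\label{BM}
Suppose that $Y$ is $n$-round, and let $B,B_1,B_2\subset Y$ and $A\subset K$ be Borel sets of positive measure. Then
\begin{enumerate}
\item $m_K\{g : m_Y(B_1\cap gB_2)>0\}\geq V_n\big(r_n(B_1)+r_n(B_2)\big)$;
\item $r_n(AB)\geq\min\big(\pi,\ r_n(A)+r_n(B)\big)$.
\end{enumerate}
\end{theorem}

\begin{remark}
On $S^n$, part (i) says that among all pairs of sets with given measures, two caps in random relative position are the least likely to meet. When $B_2$ is a cap, this is the isoperimetric inequality on the sphere.
\end{remark}

We now turn to dynamics. Let $G$ be a countable group and $A\subset G$. Let $X_A$ be the closure of $\{Ag^{-1}:g\in G\}$ in $2^G$, with the action $g.x=xg^{-1}$, and put $U=\{x\in X_A: e\in x\}$. Define $d^*(A)$ to be the maximum of $\mu(U)$ over all $G$-invariant probability measures $\mu$ on $X_A$, and to be zero if there are none. For amenable $G$ this is the upper Banach density \cite[Appendix A]{BF}. We call $A$ \emph{large} if $d^*(A)>0$, and we define $r_n(A)\in[0,\pi]$ by $V_n(r_n(A))=d^*(A)$.

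\begin{theorem}\label{dyn}
Let $G$ be a countable group acting ergodically on a standard probability space $(Z,\nu)$ by measure-preserving maps. Suppose that the Kronecker--Mackey factor of this action is an $n$-round space $K/L$. Then
\[
r_n(AB)\geq\min\big(\pi,\ r_n(A)+r_n(B)\big)
\]
for every large $A\subset G$ and every Borel set $B\subset Z$ of positive measure.
\end{theorem}

\begin{remark}
This is the higher-dimensional counterpart of the inequality of Bj\"orklund and Fish. It applies, for instance, when $G$ is a dense subgroup of $\SO(n+1)$ and $Z$ is the product of $S^n$ with a weakly mixing action. Such groups are not amenable. Whenever the factor is $S^n$, the bound is attained at all measures (Subsection \ref{sharp}).
\end{remark}

\subsection{Applications to product sets}

A group acting on itself has trivial stabilizers. If a subgroup is also allowed to act from the right, however, the group can become round. This gives an exact inequality for arbitrary sets.

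\begin{theorem}\label{average}
Suppose that either
\begin{enumerate}
\item $M$ is a compact connected Lie group with simple Lie algebra, $H<M$ is any circle subgroup, and $n=2$; or
\item $M=\SO(n+1)$ and $H=\SO(n)$, where $n\geq 2$.
\end{enumerate}
Then, for all Borel sets $A,B\subset M$ of positive measure,
\[
\int_H m_M(AhB)\,dm_H(h)\geq V_n\big(r_n(A)+r_n(B)\big).
\]
\end{theorem}

In case (ii), tubes give equality. In particular, if $A\subset\SO(3)$ has measure $a\leq1/2$, then every circle subgroup contains an element $h$ such that $m_{\SO(3)}(AhA)\geq4a(1-a)$.

Let us call $(g,h)\in M\times M$ a \emph{symmetry} of $A$ if $gAh^{-1}=A$.

\begin{corollary}\label{symmetric}
Let $M$ be a compact connected Lie group with simple Lie algebra, and let $A,B\subset M$ be open or compact sets of positive measure. If $A$ or $B$ has infinitely many symmetries, then
\[
r_2(AB)\geq\min\big(\pi,\ r_2(A)+r_2(B)\big).
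\]
In particular, \eqref{BG} holds for every open $A\subset\SO(3)$ with infinitely many symmetries.
\end{corollary}

\begin{remark}
We do not prove \eqref{BG} for sets with only finitely many symmetries, and we do not classify the cases of equality. The strong Breuillard--Green conjecture thus remains open. Remark \ref{where} points out the one step of our argument which needs a non-trivial stabilizer.
\end{remark}

\subsection{Applications to rearrangements}

For a measurable $f\geq0$ on $S^n$, let $f^*$ be the non-increasing function of $d(x,o)$ with the same distribution as $f$. For $k\geq 0$ on $\SO(n+1)$, define $k^*$ in the same way, as a function of $d(go,o)$. For $\kappa\geq0$ on $[0,\pi]$, let $\kappa^*$ be the non-increasing rearrangement with respect to $dV_n$.

\begin{corollary}\label{rearr}
Let $n\geq2$. For all non-negative measurable $f_1,f_2,k,\kappa$ as above,
\begin{enumerate}
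\item $T(f_1,f_2,k)\leq T(f_1^*,f_2^*,k^*)$;
\item $\displaystyle\iint f_1(x)\kappa(d(x,y))f_2(y)\,d\sigma_n\,d\sigma_n\leq\iint f_1^*(x)\kappa^*(d(x,y))f_2^*(y)\,d\sigma_n\,d\sigma_n$.
\end{enumerate}
Moreover, if $B_1,B_2\subset S^n$ are Borel sets of positive measure, then their distance set $\Delta=\{d(x,y):x\in B_1,\ y\in B_2\}$ satisfies $\int_\Delta dV_n\geq V_n(r_n(B_1)+r_n(B_2))$.
\end{corollary}

Part (ii) removes the monotonicity assumption on the kernel from the inequality of Baernstein and Taylor.

\subsection{A few words about the proofs}

Fix $k$ and suppose that Theorem \ref{RS} fails. We maximize $T-J_n$ over all pairs $(f_1,f_2)$, letting their integrals vary as well. After a small entropy term has been added, the maximizers are smooth (Section \ref{sec:smooth}).

The form $T$ does not change when both functions are translated from the right by the same element of $K$. Hence the derivatives of a maximizing pair solve the linearized Euler--Lagrange equation. In Section \ref{sec:gradient} we insert the \emph{lengths} of the two gradients into the second variation. This produces an inequality between the averages of $k$ and of $k\cos\Theta$, where $\Theta$ is the angle between the gradients at two independent points. On a round space, the law of $\Theta$ is that of the angle between two uniform points of $S^{n-1}$, however complicated the maximizer is. This gives an opposite inequality between the same averages. The computation in Section \ref{sec:model} shows that $J_n$ lies exactly on the border between the two, so an arbitrarily small concave perturbation of $J_n$ leads to a contradiction.

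Several ingredients have precedents. Comparing a profile with a model through a second-order differential inequality is a method of Bavard and Pansu \cite{BP} for isoperimetric problems. Testing stability against the length of the gradient is familiar from semilinear equations, see Sternberg and Zumbrun \cite{SZ}. Frank and Lieb \cite{FrL} used the second variation as a substitute for rearrangement, and the Hessian of the model functional is central in the work of Mossel and Neeman \cite{MN} on Gaussian noise stability. The passage from ergodic actions to compact groups follows \cite{BF}.

\section{Preliminaries}

\subsection{Examples of round spaces}

\begin{lemma}\label{examples}
Let $M$, $H$ and $n$ be as in either case of Theorem \ref{average}.
\begin{enumerate}
\item The Lie algebra $\fm$ of $M$ is generated by $n$-dimensional subspaces which are round for $H$. In particular, $M/L$ is $n$-round for every closed subgroup $L$ containing $H$.
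\item With the action $(g,h).y=gyh^{-1}$, the space $M$ is an $n$-round homogeneous space of $M\times H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $M=\SO(n+1)$, then $\fm=\mathfrak{so}(n)\oplus\fp$, where $H$ acts on $\fp\cong\mathbb{R}^n$ in the standard way and $[\fp,\fp]=\mathfrak{so}(n)$.

Suppose that $\fm$ is simple and $H$ is a circle. Write $\fm=\mathfrak{z}\oplus\mathfrak{q}$, where $\mathfrak z$ is the space of $\Ad(H)$-fixed vectors and $\mathfrak q$ is a sum of planes on which $H$ acts by non-trivial rotations. Each of these planes is round, and $\mathfrak q\neq0$ because $\fm$ has trivial center. Since $[\mathfrak z,\mathfrak q]\subset\mathfrak q$, the subalgebra generated by $\mathfrak q$ is normalized by both $\mathfrak z$ and $\mathfrak q$. It is thus a non-zero ideal, and so equals $\fm$.

(ii) The stabilizer of $e$ is the diagonal copy of $H$. If $\fp$ is round for $H$, then $\fp\oplus0$ is round for this stabilizer. By (i), such subspaces generate $\fm\oplus0$, which together with the diagonal spans the Lie algebra of $M\times H$.
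\end{proof}

\subsection{Lifting to the group}\label{lift}

In the proof of Theorem \ref{RS} we may replace $L$ by $L_o$, since functions on $K/L$ lift to $K/L_o$. We regard functions on $Y$ as right $L$-invariant functions on $K$, and write $dx$ for $dm_K(x)$. Then
\[
T(f_1,f_2,k)=\iint_{K\times K}k(xy^{-1})f_1(x)f_2(y)\,dx\,dy.
\]
If one of the three functions is constant, then $T$ is the product of the three integrals.

For $\xi\in\fk$, put $\partial_\xi f(x)=\frac{d}{dt}\big|_{t=0}f(x\exp t\xi)$. If $\fp$ is a round subspace and $f$ is smooth, define $\nabla f(x)\in\fp$ by $\langle\nabla f(x),\xi\rangle=\partial_\xi f(x)$ for $\xi\in\fp$. When $f$ is right $L$-invariant,
\begin{equation}\label{equiv}
\nabla f(x\ell)=\Ad(\ell)^{-1}\nabla f(x)\qquad\text{for all }\ell\in L.
\end{equation}

\subsection{Hulls and Kronecker--Mackey factors}

Let $G$ act ergodically on $(Z,\nu)$. The \emph{Kronecker--Mackey factor} is the factor generated by the finite-dimensional invariant subspaces of $L^2(\nu)$. By a theorem of Mackey \cite{Mac}, it is given by a map $q:Z\to K/L$, where $K$ is a compact group and $G$ acts on $K/L$ through a homomorphism $\tau:G\to K$ with dense image. The hypothesis of Theorem \ref{dyn} is that $K/L$ can be taken to be $n$-round.

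The two facts below are variants of lemmas in \cite[Sections 2 and 5]{BF}. Note that a point $x\in X_A$ is a subset of $G$, and that $g.x\in U$ if and only if $g\in x$.

\begin{lemma}\label{hull}
Let $A\subset G$, and let $\mu$ be an invariant probability measure on $X_A$.
\begin{enumerate}
\item For all $x\in X_A$ and all Borel sets $C\subset Z$, we have $\nu(x^{-1}C)\leq\nu(A^{-1}C)$.
\item Every $G$-invariant Borel set $E\subset X_A\times Z$ agrees, up to a $\mu\otimes\nu$-null set, with $(\mathrm{id}\times q)^{-1}(F)$ for some Borel set $F\subset X_A\times K/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $S\subset x$ is finite, then $S\subset Ag^{-1}$ for some $g\in G$. Hence $\nu(S^{-1}C)=\nu((Sg)^{-1}C)\leq\nu(A^{-1}C)$. Now let $S$ increase to $x$.

(ii) The operator $R:L^2(\mu)\to L^2(\nu)$ with kernel $1_E$ is Hilbert--Schmidt and $G$-equivariant. The eigenspaces of $RR^*$ with non-zero eigenvalues are finite-dimensional and invariant, so they consist of $q$-measurable functions. By the singular value expansion of $R$, the kernel $1_E$ is an $L^2$-limit of finite sums of functions $u(x)v(q(z))$.
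\end{proof}

\section{How to differentiate the spherical model}\label{sec:model}

\blurb{We compute the Hessian of $J_n$ in its first two variables. A single angle controls both the mixed derivative and the product of the pure derivatives.}

For $\theta\in[0,\pi]$, put
\[
W(\theta)=\int_0^\theta\cos t\,dV_{n-1}(t).
\]
Since $dV_{n-1}(t)$ is proportional to $\sin^{n-2}t\,dt$, the function $W$ is a positive multiple of $\sin^{n-1}\theta$. In particular $W\geq0$.

\begin{proposition}\label{hessian}
Fix $c\in(0,1)$ and write $J(a,b)=J_n(a,b,c)$. Then $J$ is continuous on $[0,1]^2$ and of class $C^2$ on $(0,1)^2$. For every $(a,b)\in(0,1)^2$ there is $\theta\in[0,\pi]$ such that
\[
J_{ab}=V_{n-1}(\theta),\qquad J_{aa}\leq0,\qquad J_{bb}\leq0,\qquad J_{aa}J_{bb}=W(\theta)^2 .
\]
Moreover, $J(a,b)\geq abc$ on $[0,1]^2$.
\end{proposition}

\begin{proof}
Each distance in \eqref{defJ} has distribution function $V_n$, and any two of the three distances are independent. In particular $J$ is $1$-Lipschitz in each variable, and $J(a,b)=abc$ on the boundary of the square.

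Let $\gamma=V_n^{-1}(c)$. For $s,t\in(0,\pi)$, let
\[
\Lambda(s,t)=\sigma_n\big(D(x,t)\cap D(y,\gamma)\big),\qquad\text{where }d(x,y)=s.
\]
Conditioning on $d(x,y)$ in \eqref{defJ} gives $J(a,b)=\int_0^\alpha\Lambda(s,\beta)\,dV_n(s)$. Since $\Lambda$ is continuous,
\begin{equation}\label{Ja}
J_a(a,b)=\Lambda(\alpha,\beta).
\end{equation}

We use polar coordinates $(t,\omega)$ about $x$, where $\omega\in S^{n-1}$, and we denote by $\phi(\omega)$ the angle between $\omega$ and the direction from $x$ to $y$. By the law of cosines, the point $\exp_x(t\omega)$ lies in $D(y,\gamma)$ if and only if
\[
\cos\phi(\omega)\geq\frac{\cos\gamma-\cos s\cos t}{\sin s\sin t}.
\]
Let $\theta(s,t)\in[0,\pi]$ be the angle whose cosine is the point of $[-1,1]$ nearest to the right-hand side. This function is continuous and symmetric on $(0,\pi)^2$, and up to a null set of directions the condition above reads $\phi(\omega)\leq\theta(s,t)$. Therefore $\Lambda(s,t)=\int_0^tV_{n-1}(\theta(s,t'))\,dV_n(t')$, and
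\begin{equation}\label{dt}
\partial_t\Lambda(s,t)=V_n'(t)\,V_{n-1}(\theta(s,t)).
\end{equation}

Next let $x=x_s$ move away from $y$ along a great circle at unit speed. The distance from $x_s$ to the point $\exp_{x}(t\omega)$ then increases at the rate $\cos\phi(\omega)$, so the outward normal velocity of $\partial D(x_s,t)$ at that point is $-\cos\phi(\omega)$. For every continuous function $\psi$ on $S^n$ we thus have
\[
\frac{d}{ds}\int_{D(x_s,t)}\psi\,d\sigma_n=-V_n'(t)\int_{S^{n-1}}\psi(\exp_{x_s}(t\omega))\cos\phi(\omega)\,d\sigma_{n-1}(\omega).
\]
Integrate this identity in $s$, and let $\psi$ decrease to the indicator function of $D(y,\gamma)$. The inner integral tends to $W(\theta(s,t))$, which is continuous in $s$. Hence
\begin{equation}\label{ds}
\partial_s\Lambda(s,t)=-V_n'(t)\,W(\theta(s,t)).
\end{equation}

Put $\theta=\theta(\alpha,\beta)$. From \eqref{Ja}, \eqref{dt}, \eqref{ds} and the symmetry of $J$, we see that $J$ is $C^2$ on the open square, with
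\[
J_{ab}=V_{n-1}(\theta),\qquad J_{aa}=-\frac{V_n'(\beta)}{V_n'(\alpha)}\,W(\theta),\qquad J_{bb}=-\frac{V_n'(\alpha)}{V_n'(\beta)}\,W(\theta).
\]
Finally, $J$ is concave in $a$ and equals $abc$ for $a=0$ and $a=1$, so $J\geq abc$ everywhere.
\end{proof}

The following observation turns upper bounds on $T$ into lower bounds on measures.

\begin{lemma}\label{saturate}
If $a,b>0$ and $J_n(a,b,c)\geq ab$, then $c\geq V_n(\alpha+\beta)$.
\end{lemma}

\begin{proof}
Otherwise $\gamma<\min(\pi,\alpha+\beta)$. Choose $y,z$ with $\gamma<d(y,z)<\min(\pi,\alpha+\beta)$, and choose $x$ on the shortest arc between them with $d(x,y)<\alpha$ and $d(x,z)<\beta$. These conditions are open. So the third constraint in \eqref{defJ} removes a set of positive measure from the event defined by the first two, which has measure $ab$.
\end{proof}

\section{Forcing smoothness with entropy}\label{sec:smooth}

\blurb{We show that a counterexample to Theorem \ref{RS} would produce a smooth, non-constant maximizer of a regularized functional, and we record its first and second variations.}

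Suppose that Theorem \ref{RS} fails for some $k$. Its integral $c$ lies in $(0,1)$, since otherwise both sides of the inequality equal $abc$. Convolving $k$ with a smooth approximate identity preserves $c$ and the bounds $0\leq k\leq1$, and it changes $T$ by an arbitrarily small amount. We may therefore assume that $k$ is smooth.

We fix $k$, and write $T(f_1,f_2)=T(f_1,f_2,k)$ and $J=J_n(\cdot,\cdot,c)$. Let $\mathcal C$ be the set of measurable right $L$-invariant functions $K\to[0,1]$. For a pair $(f_1,f_2)$, the letters $a$ and $b$ always denote the two integrals. Choose $\eps>0$ so that
\begin{equation}\label{violate}
T(f_1,f_2)-J(a,b)\geq3\eps\qquad\text{for some }f_1,f_2\in\mathcal C.
\end{equation}
Let $\eta(t)=-t\log t-(1-t)\log(1-t)$, and define
\begin{align*}
Q(a,b)&=J(a,b)+\eps\,a(1-a)+\eps\,b(1-b),\\
\cF(f_1,f_2)&=T(f_1,f_2)+\eps\int_K\big(\eta(f_1)+\eta(f_2)\big)\,dx-Q(a,b).
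\end{align*}

\begin{proposition}\label{maximizer}
The functional $\cF$ attains its maximum on $\mathcal C\times\mathcal C$ at a pair $(f_1,f_2)$ of smooth, non-constant functions with values in $(0,1)$. If we set
\[
E_i(\varphi)=\eps\int_K\frac{\varphi^2}{f_i(1-f_i)}\,dx\qquad(i=1,2),
\]
then the following statements hold.
\begin{enumerate}
\item For every $\xi\in\fk$,
\[
E_1(\partial_\xi f_1)=T(\partial_\xi f_1,\partial_\xi f_2)=E_2(\partial_\xi f_2).
\]
\item If $\varphi_1,\varphi_2$ are bounded right $L$-invariant functions with integral $1$, then for all real $s,t$,
\[
\big(E_1(\varphi_1)+Q_{aa}\big)s^2+\big(E_2(\varphi_2)+Q_{bb}\big)t^2\geq2st\,\big(T(\varphi_1,\varphi_2)-Q_{ab}\big),
\]
where the derivatives of $Q$ are evaluated at $(a,b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\mathcal C$ is weakly compact in $L^2(K)$. The form $T$ is weakly continuous on $\mathcal C\times\mathcal C$, since its kernel defines a compact operator, and $Q(a,b)$ is weakly continuous too. The entropy term is concave and norm-continuous, hence weakly upper semicontinuous. Thus a maximizer $(f_1,f_2)$ exists.

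By \eqref{violate}, the maximum is at least $5\eps/2$. Since $0\leq\eta\leq\log2$ and $Q\geq J$, the maximizer satisfies
\[
T(f_1,f_2)-J(a,b)\geq\big(\tfrac52-2\log2\big)\eps>0.
\]
If $f_1$ or $f_2$ were constant almost everywhere, we would have $T(f_1,f_2)=abc\leq J(a,b)$ by Proposition \ref{hessian}. So neither function is constant. In particular $(a,b)\in(0,1)^2$, and $Q$ is $C^2$ near this point.

Define the smooth functions
\[
u_1(x)=\int_Kk(xy^{-1})f_2(y)\,dy\qquad\text{and}\qquad u_2(y)=\int_Kk(xy^{-1})f_1(x)\,dx.
\]
The substitution $y\mapsto yg$ shows that
\begin{equation}\label{commute}
u_1(xg)=\int_Kk(xy^{-1})f_2(yg)\,dy\qquad\text{for all }g\in K,
\end{equation}
and similarly for $u_2$. In particular, $u_1$ and $u_2$ are right $L$-invariant.

For $f\in\mathcal C$, put $\mathcal L(f)=\int_K\big((u_1-Q_a)f+\eps\eta(f)\big)\,dx$, where $Q_a=Q_a(a,b)$. By concavity of $\eta$,
\[
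0\geq\cF\big((1-t)f_1+tf,f_2\big)-\cF(f_1,f_2)\geq t\big(\mathcal L(f)-\mathcal L(f_1)\big)+o(t)\qquad(t\downarrow0).
\]
Hence $f_1$ maximizes $\mathcal L$ on $\mathcal C$. At each point, the integrand of $\mathcal L$ has the unique maximizer $(1+e^{-(u_1-Q_a)/\eps})^{-1}$, and this function belongs to $\mathcal C$. It therefore equals $f_1$ almost everywhere. The same reasoning applies to $f_2$. After modification on null sets, $f_1$ and $f_2$ are thus smooth, take values in a compact subset of $(0,1)$, and satisfy
\begin{equation}\label{EL}
\eps\log\frac{f_1}{1-f_1}=u_1-Q_a,\qquad\eps\log\frac{f_2}{1-f_2}=u_2-Q_b.
\end{equation}

(i) Applying $\partial_\xi$ to the first equation in \eqref{EL} and using \eqref{commute}, we get
\[
\frac{\eps\,\partial_\xi f_1(x)}{f_1(x)(1-f_1(x))}=\int_Kk(xy^{-1})\,\partial_\xi f_2(y)\,dy.
\]
Multiply by $\partial_\xi f_1(x)$ and integrate to obtain the first identity. The second follows in the same way from the equation for $f_2$.

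(ii) For small $|\lambda|$, the pair $(f_1+\lambda s\varphi_1,f_2+\lambda t\varphi_2)$ lies in $\mathcal C\times\mathcal C$. Since $\eta''(p)=-1/(p(1-p))$, the second derivative of $\cF$ along this line at $\lambda=0$ is
\[
2st\,T(\varphi_1,\varphi_2)-s^2E_1(\varphi_1)-t^2E_2(\varphi_2)-\big(Q_{aa}s^2+2Q_{ab}st+Q_{bb}t^2\big).
\]
By maximality, it is not positive.
\end{proof}

\section{The gradient trick}\label{sec:gradient}

\blurb{We test the second variation against the lengths of the two gradients. This gives two incompatible estimates, and proves Theorem \ref{RS}.}

We keep the assumption that Theorem \ref{RS} fails, and let $(f_1,f_2)$ be the pair from Proposition \ref{maximizer}. Let $\theta$ be the angle that Proposition \ref{hessian} attaches to $(a,b)$, and put $q_1=-Q_{aa}$ and $q_2=-Q_{bb}$. Then $q_1=|J_{aa}|+2\eps$ and $q_2=|J_{bb}|+2\eps$, so
\begin{equation}\label{strict}
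Q_{ab}=V_{n-1}(\theta)\qquad\text{and}\qquad\sqrt{q_1q_2}>W(\theta).
\end{equation}

\subsection{The test functions}

The set $\{\xi\in\fk:\partial_\xi f_1=0\}$ is a Lie subalgebra which contains the Lie algebra of $L$. It is not all of $\fk$, because $K$ is connected and $f_1$ is not constant. Since $Y$ is $n$-round, there is a round subspace $\fp$ of dimension $n$ for which the gradient $\nabla f_1$ of Subsection \ref{lift} is not identically zero. We fix such a subspace.

Summing Proposition \ref{maximizer} (i) over an orthonormal basis of $\fp$ gives
\begin{equation}\label{sum}
E_1(|\nabla f_1|)=\iint k(xy^{-1})\,\langle\nabla f_1(x),\nabla f_2(y)\rangle\,dx\,dy=E_2(|\nabla f_2|).
\end{equation}
The left-hand side is positive, so $\nabla f_2$ is not identically zero either. Put
\[
P_i=\int_K|\nabla f_i|\,dx\qquad\text{and}\qquad\varphi_i=|\nabla f_i|/P_i\qquad(i=1,2).
\]
The functions $\varphi_i$ are continuous, have integral $1$, and are right $L$-invariant by \eqref{equiv}.

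Let $\bE$ denote expectation with respect to the probability measure $\varphi_1(x)\varphi_2(y)\,dx\,dy$ on $K\times K$. Almost surely both gradients are non-zero, and we denote by $\Theta(x,y)\in[0,\pi]$ the angle between $\nabla f_1(x)$ and $\nabla f_2(y)$. Set
\[
v=\bE\big[k(xy^{-1})\big]\qquad\text{and}\qquad w=\bE\big[k(xy^{-1})\cos\Theta\big].
\]
Then $v=T(\varphi_1,\varphi_2)$, and the middle term of \eqref{sum} is $wP_1P_2$. Hence $w>0$, and
\begin{equation}\label{E}
E_1(\varphi_1)=w\,\frac{P_2}{P_1},\qquad E_2(\varphi_2)=w\,\frac{P_1}{P_2}.
\end{equation}

\subsection{Two estimates}

The first estimate comes from maximality.

\begin{lemma}\label{lower}
We have $w>W(\theta)+|v-V_{n-1}(\theta)|$.
\end{lemma}

\begin{proof}
Write $e_i=E_i(\varphi_i)$. By Proposition \ref{maximizer} (ii), the quadratic form
\[
(e_1-q_1)s^2-2(v-Q_{ab})st+(e_2-q_2)t^2
\]
is non-negative. Thus $e_i\geq q_i$ and $|v-Q_{ab}|\leq\sqrt{(e_1-q_1)(e_2-q_2)}$. By the Cauchy--Schwarz inequality and \eqref{E},
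\[
\sqrt{q_1q_2}+|v-Q_{ab}|\leq\sqrt{q_1q_2}+\sqrt{(e_1-q_1)(e_2-q_2)}\leq\sqrt{e_1e_2}=w.
\]
The lemma now follows from \eqref{strict}.
\end{proof}

The second estimate comes from roundness.

\begin{lemma}\label{upper}
We have $w\leq W(\theta)+|v-V_{n-1}(\theta)|$.
\end{lemma}

\begin{proof}
The measure $\varphi_1(x)\,dx$ is right $L$-invariant. By \eqref{equiv}, the law of the unit vector $\nabla f_1(x)/|\nabla f_1(x)|$ under this measure is $\Ad(L)$-invariant. Since $\Ad(L)$ is transitive on the unit sphere of $\fp$, this law is uniform. As $x$ and $y$ are independent, $\Theta$ has distribution function $V_{n-1}$. Therefore
\[
\bE\big[1_{\{\Theta\leq\theta\}}\big]=V_{n-1}(\theta)\qquad\text{and}\qquad\bE\big[1_{\{\Theta\leq\theta\}}\cos\Theta\big]=W(\theta).
\]
Because $0\leq k\leq1$, we have the pointwise inequality
\[
\big(k(xy^{-1})-1_{\{\Theta\leq\theta\}}\big)(\cos\Theta-\cos\theta)\leq0.
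\]
Taking expectations gives $w-W(\theta)\leq\cos\theta\,\big(v-V_{n-1}(\theta)\big)$, which implies the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{RS}}

Lemma \ref{lower} and Lemma \ref{upper} contradict each other. Hence there is no counterexample. \qed

\begin{remark}\label{where}
The stabilizer is needed only to identify the law of $\Theta$ in Lemma \ref{upper}. When $L$ is trivial, we cannot exclude that the gradients concentrate near a few directions, and the estimate in that lemma is then unavailable.
\end{remark}

\section{Proofs of the main theorems}

\blurb{The remaining results follow from Theorem \ref{RS} by choosing the space and the three functions suitably. For ergodic actions we must first pass to the Kronecker--Mackey factor.}

\subsection{Proof of Theorem \ref{BM}}

(i) Let $a$ and $b$ be the measures of $B_1$ and $B_2$, and let $\Omega=\{g:m_Y(B_1\cap gB_2)>0\}$. The function $g\mapsto m_Y(B_1\cap gB_2)$ has integral $ab$ and vanishes outside $\Omega$. By Theorem \ref{RS},
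\[
ab=T(1_{B_1},1_{B_2},1_\Omega)\leq J_n(a,b,m_K(\Omega)),
\]
and Lemma \ref{saturate} finishes the proof.

(ii) Let $C=Y\setminus AB$. We may assume that $C$ has positive measure. Since $C\cap gB=\emptyset$ for all $g\in A$, part (i) gives
\[
V_n\big(r_n(C)+r_n(B)\big)\leq1-m_K(A)=V_n\big(\pi-r_n(A)\big)<1.
\]
Hence $r_n(C)+r_n(B)\leq\pi-r_n(A)$. As $r_n(C)=\pi-r_n(AB)$, this is the claim. \qed

\subsection{Proof of the dynamical result}

\subsubsection{Proof of Theorem \ref{dyn}}

Write $Y=K/L$ and $C=Z\setminus AB$. We may assume that $\nu(C)>0$. Choose an invariant probability measure $\mu$ on $X_A$ with $\mu(U)=d^*(A)$, and consider the invariant set
\[
E=(X_A\times Z)\setminus G(U\times C).
\]
Its fiber over $x$ is $Z\setminus x^{-1}C$. Since $A^{-1}C$ is disjoint from $B$, Lemma \ref{hull} (i) shows that every fiber has measure at least $\nu(B)$. Let $F\subset X_A\times Y$ be the set provided by Lemma \ref{hull} (ii), and let $F_x\subset Y$ denote its fibers. For $\mu$-almost every $x$ and all $g\in G$,
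\begin{equation}\label{fibers}
m_Y(F_x)\geq\nu(B)\qquad\text{and}\qquad F_{g.x}=\tau(g)F_x\ \text{ modulo null sets}.
\end{equation}

Let $f:Y\to[0,1]$ be the conditional expectation of $1_C$ on the factor $Y$, and put $I=\{f>0\}$. Then $m_Y(I)\geq\nu(C)$. Because $E$ is disjoint from $U\times C$, we have $\int_U\int_{F_x}f\,dm_Y\,d\mu(x)=0$. Thus the function
\[
\Psi(x,h)=m_Y(I\cap hF_x),\qquad x\in X_A,\ h\in K,
\]
satisfies $\Psi(x,e)=0$ for $\mu$-almost every $x\in U$.

The function $\Psi$ is continuous in $h$, and by \eqref{fibers} we have $\Psi(g.x,h\tau(g)^{-1})=\Psi(x,h)$ for almost every $x$ and all $g,h$. Consequently, the law of $\Psi(\cdot,h)$ under $\mu$ depends weakly continuously on $h$, and is unchanged when $h$ is multiplied from the right by an element of $\tau(G)$. Since $\tau(G)$ is dense, this law does not depend on $h$. Hence
\[
\mu\otimes m_K\{\Psi=0\}=\mu\{x:\Psi(x,e)=0\}\geq\mu(U)=d^*(A).
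\]
By Fubini's theorem, there is a point $x$ with $m_Y(F_x)\geq\nu(B)$ and $m_K\{h:\Psi(x,h)=0\}\geq d^*(A)$. Theorem \ref{BM} (i), applied to $I$ and $F_x$, now gives
\[
V_n\big(r_n(C)+r_n(B)\big)\leq1-d^*(A)=V_n\big(\pi-r_n(A)\big)<1,
\]
and we conclude as in the proof of Theorem \ref{BM} (ii). \qed

\subsubsection{The bound is attained}\label{sharp}

Suppose that the factor is $S^n$, with $K=\SO(n+1)$. Let $r,s>0$ with $r+s<\pi$, and put
\[
A=\tau^{-1}(N(r))\qquad\text{and}\qquad B=q^{-1}(D(o,s)).
\]
For almost every $h\in K$, the countable set $\tau(G)h$ misses the boundary of $N(r)$. For such $h$, the set $x_h=\{g:\tau(g)h\in N(r)\}$ is the limit of $Ag_j^{-1}$ whenever $\tau(g_j)\to h$, so it belongs to $X_A$. The map $h\mapsto x_h$ is equivariant, and it pushes $m_K$ forward to an invariant measure which gives $U$ the mass $V_n(r)$. Thus $r_n(A)\geq r$. On the other hand, $r_n(AB)\leq r+s$ by \eqref{add}. Theorem \ref{dyn} now forces $r_n(A)=r$ and $r_n(AB)=r+s$.

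\subsection{Proofs of the product set results}

\subsubsection{Proof of Theorem \ref{average}}

By Lemma \ref{examples} (ii), Theorem \ref{BM} (i) applies to the action of $M\times H$ on $M$. Take $B_1=A$ and $B_2=B^{-1}$. If $A$ meets $gB^{-1}h^{-1}$, then $g\in AhB$. Therefore
\[
\int_Hm_M(AhB)\,dm_H(h)=m_{M\times H}\{(g,h):g\in AhB\}\geq V_n\big(r_n(A)+r_n(B)\big).\qed
\]

\subsubsection{Proof of Corollary \ref{symmetric}}

Since $(AB)^{-1}=B^{-1}A^{-1}$, we may assume that $A$ is the set with infinitely many symmetries. As $A$ is open or compact, its symmetries form a closed subgroup of $M\times M$. This subgroup is infinite, so it contains a circle $S$.

Suppose first that $S$ projects non-trivially to the second factor. Its image $H$ is then a circle, and for every $h\in H$ there is $g\in M$ with $Ah=gA$. Thus $m_M(AhB)=m_M(AB)$ for all $h\in H$, and Theorem \ref{average} gives the result.

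Otherwise $S=H\times\{e\}$ for a circle $H$, and $HA=A$. Then $A^{-1}$ is the lift of a subset of $M/H$, and $(AB)^{-1}=B^{-1}A^{-1}$ is the lift of its action set under $B^{-1}$. The space $M/H$ is $2$-round by Lemma \ref{examples} (i), so Theorem \ref{BM} (ii) applies.

For the last assertion, note that if $a=V_2(r)\leq1/2$, then $V_2(2r)=\sin^2r=4a(1-a)$. \qed

\subsection{Proof of Corollary \ref{rearr}}

For indicator functions, (i) is Theorem \ref{RS} with $Y=S^n$. The general case follows by writing each function as the integral of the indicators of its superlevel sets.

For (ii), put $\tilde\kappa(x)=\kappa(d(x,o))$ and $\tilde f_2(g)=f_2(go)$. Since $d(g^{-1}x,o)=d(x,go)$, the left-hand side of (ii) equals $T(f_1,\tilde\kappa,\tilde f_2)$. In the same way, the right-hand side equals $T(f_1^*,(\tilde\kappa)^*,(\tilde f_2)^*)$. So (ii) follows from (i).

Finally, let $a$ and $b$ be the measures of $B_1$ and $B_2$, and apply (ii) with $f_i=1_{B_i}$ and $\kappa=1_\Delta$. The left-hand side is $ab$, and the right-hand side is $J_n(a,b,\int_\Delta dV_n)$. Lemma \ref{saturate} gives the last assertion. \qed

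\end{document}
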